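\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\p}{\partial}

\begin{document}
\title{Likelihood ratios in Wishart ensembles:\\ The case of a general covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider real and complex $N\times N$ Wishart ensembles with $M$ degrees of freedom, where $N/M\to c\in(0,\infty)$ and the covariance matrix has an arbitrary limiting spectrum in a compact subset of $(0,\infty)$. We determine when a change in finitely many population eigenvalues can be detected from the sample eigenvalues. The answer depends on the open set $K$ that lies outside the physical sheet of the spectral curve. If the eigenvalues move inside $K$, the two ensembles are contiguous. In all other cases, including the critical ones, they are asymptotically singular. In the contiguous case we show that the log likelihood ratio is asymptotically a Gaussian linear statistic, and we express its variance through the Riemann maps of $K$. This gives the optimal power for detecting weak principal components in correlated noise with unknown eigenvectors.
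\end{abstract}

\section{Introduction}

Let $X$ be an $M\times N$ array of independent standard Gaussian variables, real ($\beta=1$) or complex ($\beta=2$), with $\E|X_{ij}|^2=1$. Let $\Sigma_N$ be positive definite, and real if $\beta=1$, with eigenvalues $a=(a_1,\ldots,a_N)$. The law of the eigenvalues $y_1,\ldots,y_N$ of
\[
B_N=\frac1M\Sigma_N^{1/2}X^*X\Sigma_N^{1/2}
\]
depends only on $a$, and we call it $\PP_a$. Our standing assumption is that, as $N\to\infty$,
\begin{equation}\label{eq:A}
\frac NM\to c\in(0,\infty),\qquad a_j\in J,\qquad \frac1N\sum_{j=1}^N\delta_{a_j}\to H\ \text{weakly},
\end{equation}
where $J\subset(0,\infty)$ is a fixed compact interval. No regularity of $H$ and no rate of convergence is required.

We will compare $\PP_a$ with $\PP_{a'}$ for a perturbation $a'$ of $a$. The comparison is governed by
\begin{equation}\label{eq:K}
d\omega(t)=ct^2dH(t),\qquad \Phi(w)=\int\frac{d\omega(t)}{|t-w|^2},\qquad K=\{w\in\C:\Phi(w)>1\},
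\end{equation}
where $\Phi$ may be infinite. Recall that two sequences of laws are mutually contiguous if the same sequences of events have vanishing probability under both.

\begin{theorem}\label{thm:dich}
Let $a$ and $a'$ satisfy (\ref{eq:A}) and agree except in their first $r$ entries, which are fixed numbers $\theta_1\le\cdots\le\theta_r$ and $\theta_1'\le\cdots\le\theta_r'$ respectively.
\begin{enumerate}
\item If the closed segment joining $\theta_i$ and $\theta_i'$ lies in $K$ whenever $\theta_i\ne\theta_i'$, then $\PP_a$ and $\PP_{a'}$ are mutually contiguous.
\item Otherwise their total variation distance tends to $1$.
\end{enumerate}
\end{theorem}

In the first case we can find the likelihood ratio. Each component of $K$ is simply connected and symmetric about $\R$ (see Section \ref{se:sheet}). Let $g$ map each component conformally onto the unit disc, with $g$ real on $\R$. For $t,x\in K\cap\R$ in the same component, put
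\begin{equation}\label{eq:I}
\mathcal I(t,x)=\frac\beta2\left(\frac1{(t-x)^2}-\frac{g'(t)g'(x)}{(g(t)-g(x))^2}+\frac{g'(t)g'(x)}{(1-g(t)g(x))^2}\right),
\end{equation}
which is analytic across $t=x$. For $t,x$ in different components, put $\mathcal I(t,x)=\frac\beta2(t-x)^{-2}$. The next result does not need the perturbation to have finite rank.

\begin{theorem}\label{thm:lan}
Let $a$ and $a'$ satisfy (\ref{eq:A}), with $\sum_j|a_j'-a_j|$ bounded. Suppose that the segments joining $a_j$ to $a_j'$, for $a_j\neq a_j'$, lie in a fixed compact set $E\subset K\cap\R$. Suppose also that the signed measures $\nu_N$ defined by
\begin{equation}\label{eq:nu}
\int\varphi\,d\nu_N=\sum_{j=1}^N\int_{a_j}^{a_j'}\varphi(t)\,dt
\end{equation}
converge weakly to $\nu$. Then, in distribution under $\PP_a$,
\begin{equation}\label{eq:lan}
\log\frac{d\PP_{a'}}{d\PP_a}\longrightarrow\mathcal N\left(-\frac{\sigma^2}2,\sigma^2\right),\qquad
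\sigma^2=\iint\mathcal I(t,x)\,d\nu(t)d\nu(x).
\end{equation}
Moreover, there are nonrandom functions $f_N$ such that the log likelihood ratio differs from $\sum_if_N(y_i)$ by a quantity that tends to $0$ in probability.
\end{theorem}

This gives the power envelope. Let $\Psi$ be the standard normal distribution function.

\begin{corollary}\label{cor:power}
In Theorem \ref{thm:lan}, let $\sigma>0$. Consider all tests based on $X\Sigma_N^{1/2}$ that have level $\alpha\in(0,1)$ for every covariance matrix with spectrum $a$. The largest power that such a test can guarantee against every covariance matrix with spectrum $a'$ tends to $\Psi(\sigma+\Psi^{-1}(\alpha))$. It is attained asymptotically by a linear statistic of the eigenvalues.
\end{corollary}

In the regular 1 cut case the linear statistic is explicit. Let $m(z)$ be the Stieltjes transform of the limiting eigenvalue distribution of $\frac1MX\Sigma_NX^*$, and let $w(z)=-1/m(z)$.

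\begin{theorem}\label{thm:explicit}
Suppose that $K$ is connected and contains $\supp H$, and that a single eigenvalue is moved from $\theta\in K$ to $\theta'\in K$, $\theta'\neq\theta$. Normalize $g$ by $g(\theta)=0$ and let $\rho=g(\theta')$. The boundary values $w(y+i0)$ lie on $\p K$ for $y$ in an interval $[\lambda_1,\lambda_2]$, and
\begin{equation}\label{eq:f}
f(y)=-\beta\log\left|1-\rho\,g\bigl(w(y+i0)\bigr)\right|
\end{equation}
is analytic on this interval. For any compactly supported $C^1$ extension of $f$,
\[
\log\frac{d\PP_{a'}}{d\PP_a}-\left(\sum_if(y_i)-\E_a\sum_if(y_i)-\frac{\sigma^2}2\right)\to0
\]
in probability, where
\begin{equation}\label{eq:sigma1}
\sigma^2=\frac\beta2\log\frac{\rho^2}{(1-\rho^2)(\theta'-\theta)^2g'(\theta)g'(\theta')}.
\end{equation}
\end{theorem}

\begin{remark}
If $H=\delta_1$ and $\theta=1$, then $g(w)=(w-1)/\sqrt c$ and (\ref{eq:sigma1}) becomes $\sigma^2=-\frac\beta2\log(1-(\theta'-1)^2/c)$. For $\beta=1$ this is the formula of Onatski, Moreira and Hallin \cite{OMH1}.
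\end{remark}

The limits of detection for weak principal components in correlated noise have been an open problem. Baik, Ben Arous and P\'ech\'e \cite{BBP} found the threshold above which a spike produces an outlier. Outliers and the exact separation of eigenvalues are also understood for general $H$ \cite{BY}, \cite{BS99}. These results provide consistent tests in the noncritical situations of part 2 of Theorem \ref{thm:dich}, under separation assumptions on the population spectrum. They do not exclude better tests below the threshold. For that one needs the likelihood ratio, which was found for finite rank perturbations of the identity in \cite{OMH1}, \cite{OMH2}, \cite{On}, and for related spiked models in \cite{JO}, \cite{PWBM}, \cite{BM}. In those works the null hypothesis is isotropic, or can be made so, and the likelihood ratio is an integral over finitely many directions. For general $H$ it is a quotient of two spherical integrals of full rank, each of which is exponential in $N^2$.

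The closest work to ours is that of Dobriban \cite{Do}, who considered the testing problem for general $H$. He characterized the best \emph{linear} statistic by a Fredholm equation of the first kind, which he solved numerically. This bounds the optimal power from below. As far as we know, neither a matching upper bound nor contiguity up to the threshold was known when $H$ is not a point mass. Our theorems give both, together with the optimal power in closed form.

The results also give a statistical meaning to the phase transition in the model of Mo \cite{Mo}.

\begin{corollary}\label{cor:two}
Let $c<1$. Let $\Sigma_N$ have $N_1$ eigenvalues equal to $b\ne1$ and the rest equal to $1$, with $N_1/N$ converging in $(0,1)$. Fix an integer $k\neq0$. The ensembles with multiplicities $N_1$ and $N_1+k$ are contiguous if the spectral curve has a pair of non-real ramification points, which is the 1 cut case of \cite{Mo}. Otherwise they are asymptotically singular.
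\end{corollary}

Our starting point is the idea used in \cite{Mo} to handle the spectral curve. There, one branch of the curve is recognized as a Stieltjes transform, its positivity fixes the sheet structure without solving the equation, and what remains is a question about harmonic functions. In the coordinate $w$, the same argument shows that the physical sheet is the exterior of $K$. When $H$ has finitely many atoms, $K$ is therefore made of the remaining sheets. We show in Sections \ref{se:stie} and \ref{se:geo} that the best linear statistic corresponds to a Dirichlet problem on $K$.

The main difficulty is to show that no other function $F$ of the eigenvalues does better. In Section \ref{se:fisher} we regard the derivatives $\p_{a_j}\E_aF$ as the values of one function at the points $a_j$. The variance of $F$ controls the divided differences of this function, and we deduce that its limit is analytic on $K$. This gives the exact limit of the Fisher information, which is integrated in Section \ref{se:lr}. No asymptotics of spherical integrals are needed.

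Several ingredients are known. Lemma \ref{le:sheet} goes back to Silverstein and Choi \cite{SC} and Biane \cite{Bi}, and the same domain is used for estimation by Deitmar \cite{De}. The link between linear statistics and Dirichlet energy is familiar from the Gaussian free field (see e.g.\ \cite{DP}), and (\ref{eq:I}) is a combination of the kernels of Bergman and Schiffer \cite{BSc}. Lemma \ref{le:var} is a bound of Bhattacharyya type \cite{Bh}. Cycles were used in covariance problems in \cite{KV} and \cite{BM}.

\section{Stieltjes transform and linear statistics}\label{se:stie}

\subsection{The physical sheet}\label{se:sheet}

We may take $\Sigma_N$ diagonal. Let $S=\frac1MX\Sigma_NX^*=\sum_ja_jx_jx_j^*$, where the $x_j$ are the columns of $X/\sqrt M$. It has the same nonzero eigenvalues as $B_N$. By the Marchenko--Pastur theorem \cite{SB}, for $z$ in the upper half plane $\C^+$, $\frac1M\tr(S-z)^{-1}$ converges in probability to a Stieltjes transform $m(z)\in\C^+$ with $z=-\frac1m+c\int\frac{t\,dH(t)}{1+tm}$. In the variable $w=-1/m$ this is the spectral curve
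\[
z(w)=w+c\int t\,dH(t)+\int\frac{d\omega(t)}{w-t},
\]
and we have
\begin{equation}\label{eq:quot}
\frac{z(w)-z(w')}{w-w'}=1-\int\frac{d\omega(t)}{(t-w)(t-w')}.
\end{equation}

The function $\Phi$ is lower semicontinuous, is continuous off $\supp\omega$ and vanishes at infinity. Also, $\Phi(x+i\eta)$ is even in $\eta$ and strictly decreasing in $|\eta|$. Hence $K$ is open and bounded, and with each point $\zeta$ it contains the segment $[\bar\zeta,\zeta]$. Its components are thus symmetric and simply connected. We write
\[
K^+=K\cap\C^+,\qquad \Omega=\{w\in\C^+:\Phi(w)<1\}.
\]

\begin{lemma}\label{le:sheet}
The map $z(w)$ is a conformal bijection from $\Omega$ to $\C^+$, with inverse $-1/m(z)$.
\end{lemma}

\begin{proof}
Taking $w'=\bar w$ in (\ref{eq:quot}) gives $\im z(w)=(1-\Phi(w))\im w$. So $z(\Omega)\subset\C^+$. Since $m$ is a Stieltjes transform, $-1/m(z)$ lies in $\C^+$, and the same identity puts it in $\Omega$. This gives surjectivity. For $w,w'\in\Omega$ the integral in (\ref{eq:quot}) has modulus less than $1$ by the Cauchy--Schwarz inequality, which gives injectivity.
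\end{proof}

\subsection{Mean and covariance}

For $w$ in $\Omega$ or in its reflection, let $Y_w=\tr\log(S-z(w))$, with the principal branch.

\begin{lemma}\label{le:clt}
Assume (\ref{eq:A}).
\begin{enumerate}
\item $\p_{a_j}\E_aY_w-(a_j-w)^{-1}\to0$ uniformly in $j$.
\item The variables $Y_w-\E_aY_w$ converge jointly, in distribution and in moments, to centered Gaussian variables whose product has expectation
\begin{equation}\label{eq:cov}
\frac2\beta\log\frac{w-w'}{z(w)-z(w')}=\frac2\beta\sum_{k\ge1}\frac1k\left(\int\frac{d\omega(t)}{(t-w)(t-w')}\right)^k.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\p_{a_j}Y_w=x_j^*(S-z)^{-1}x_j=q_j/(1+a_jq_j)$, where $q_j=x_j^*(S-a_jx_jx_j^*-z)^{-1}x_j$. The resolvent in $q_j$ is bounded and independent of $x_j$, so $q_j\to m(z)$ in probability, uniformly in $j$. Since $|\p_{a_j}Y_w|\le|x_j|^2/|\im z|$, we may take expectations. Part 1 follows from $m/(1+a_jm)=(a_j-w)^{-1}$.

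For part 2 we use the theorem of Bai and Silverstein \cite[Theorem 1.1]{BS04}. Under (\ref{eq:A}), it states that the centered linear statistics of functions analytic near $[0,(1+\sqrt c)^2\max J]$ are asymptotically jointly Gaussian, with covariance
\[
-\frac1{2\beta\pi^2}\oint\!\!\oint f_1(z_1)f_2(z_2)\frac{m'(z_1)m'(z_2)}{(m(z_1)-m(z_2))^2}dz_1dz_2,
\]
where the contours are disjoint and surround this interval. The kernel equals $\p_{z_1}\p_{z_2}\log\frac{w(z_1)-w(z_2)}{z_1-z_2}+(z_1-z_2)^{-2}$, and the last term contributes nothing. Take $f_1=\log(\cdot-z(w))$ and $f_2=\log(\cdot-z(w'))$. Integrating by parts and taking the residues outside the contours gives (\ref{eq:cov}). Finally, $Y_w$ is a Lipschitz function of $X$ with a constant independent of $N$, so Gaussian concentration gives the convergence of moments.
\end{proof}

The lemma holds for every sequence satisfying (\ref{eq:A}). In the setting of our theorems it therefore holds uniformly on the line segment from $a$ to $a'$.

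\section{A Dirichlet problem on the remaining sheets}\label{se:geo}

\subsection{The space of linear statistics}

Let $\DD$ be the completion of the real space $C_c^\infty(\C^+)$ for the inner product
\[
\langle h_1,h_2\rangle=\frac\beta{2\pi}\int_{\C^+}\nabla h_1\cdot\nabla h_2 .
\]
It is a space of functions by Hardy's inequality $\int h^2/(\im w)^2\le4\int|\nabla h|^2$. Let $G(w,w')=\log|w-\bar w'|-\log|w-w'|$ be the Green function of $\C^+$. By Lemma \ref{le:sheet}, the Green function of $\Omega$ is $G_\Omega(w,w')=G(z(w),z(w'))$. We extend it by zero and put
\[
R_w=\frac1\beta\bigl(G(\cdot,w)-G_\Omega(\cdot,w)\bigr),\qquad
e_w(t)=\frac1{2i}\left(\frac1{t-w}-\frac1{t-\bar w}\right),\qquad w\in\Omega.
\]
The elements of $\DD$ that are harmonic in $\Omega$ form the orthogonal complement of $C_c^\infty(\Omega)$. The function $R_w$ is one of them, and for any such $h$ we have
\begin{equation}\label{eq:repr}
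\langle h,R_w\rangle=h(w).
\end{equation}
To see this, average the pole of both Green functions over a small smooth radial bump around $w$. This does not change $R_w$. The $G_\Omega$ term then lies in the closure of $C_c^\infty(\Omega)$, and the $G$ term gives the mean value of $h$.

Let $\HH_0$ be the real linear span of the $R_w$ and let $\HH$ be its closure. To $h=\sum c_iR_{w_i}$ we attach the function and the linear statistic
\[
\varphi_h=\sum c_ie_{w_i},\qquad Z(h)=\sum c_i\im Y_{w_i}.
\]
By (\ref{eq:cov}), the limiting covariance of $\im Y_w$ and $\im Y_{w'}$ is $\frac1\beta(G-G_\Omega)(w,w')=\langle R_w,R_{w'}\rangle$. Thus Lemma \ref{le:clt} says that the $Z(h)$ are asymptotically Gaussian, with
\begin{equation}\label{eq:Z}
\operatorname{Cov}_a(Z(h_1),Z(h_2))\to\langle h_1,h_2\rangle,\qquad \p_{a_j}\E_aZ(h)-\varphi_h(a_j)\to0.
\end{equation}

Let $\mu$ be a finite signed measure with compact support in $K\cap\R$, and let $P_\mu(w)=\int e_w\,d\mu$, which is $\pi$ times its Poisson integral. We call $h\in\DD$ \emph{admissible} for $\mu$ if $h=P_\mu$ on $\Omega$. An example is $(1-\chi)P_\mu$, where $\chi\in C_c^\infty(K)$ equals $1$ near $\supp\mu$. By (\ref{eq:repr}), all admissible functions have the same orthogonal projection $h_\mu$ onto $\HH$. This projection is admissible, and
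\begin{equation}\label{eq:hmu}
\langle h_\mu,h\rangle=\int\varphi_h\,d\mu,\qquad h\in\HH_0.
\end{equation}
The example also shows that $x\mapsto h_{\delta_x}$ is continuous on $K\cap\R$ and that $h_\mu=\int h_{\delta_x}d\mu(x)$.

\subsection{Solution by conformal maps}

\begin{lemma}\label{le:dense}
If $\psi\in\DD$ vanishes on $\Omega$, then it is in the closure of $C_c^\infty(K^+)$.
\end{lemma}

\begin{proof}
By Hardy's inequality we can cut $\psi$ off near $\R$ with a small error. The result is supported in a compact set $\{\im w\ge\epsilon,\ \Phi\ge1\}$. A small downward translation moves this set into $K^+$, because $\Phi$ is strictly decreasing in $\im w$. We then mollify.
\end{proof}

\begin{lemma}\label{le:kernel}
We have $\|h_\mu\|^2=\iint\mathcal I\,d\mu\,d\mu$.
\end{lemma}

\begin{proof}
In $K^+$ we have $R_w=G(\cdot,w)/\beta$, and its upward normal derivative at $t\in K\cap\R$ is $\p_\eta R_w(t)=\frac2\beta e_w(t)$. By (\ref{eq:hmu}),
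\begin{equation}\label{eq:normal}
\langle h_{\delta_t},h\rangle=\frac\beta2\p_\eta h(t)
\end{equation}
for $h\in\HH_0$. These functions have odd harmonic extensions to $K$, and convergence in $\DD$ implies locally uniform convergence of the extensions. So (\ref{eq:normal}) holds on $\HH$.

Let $x$ be a real point of a component $K_0$. Define
\[
Q(w)=-g'(x)\im\left(\frac1{g(w)-g(x)}+\frac{g(w)}{1-g(w)g(x)}\right)
\]
on $K_0\cap\C^+$ and $Q=0$ elsewhere, and let $h=P_{\delta_x}-Q$. The poles at $x$ cancel. The two terms in the bracket are conjugate when $|g(w)|=1$. Take $\chi\in C_c^\infty(K_0)$ equal to $1$ near $x$. In the coordinate $g$, the difference $h-(1-\chi)P_{\delta_x}$ is smooth on a closed half disc and vanishes on its boundary. By the conformal invariance of the Dirichlet integral it belongs to $\DD$, so $h$ is admissible.

Since $h$ is harmonic in $K^+$, Lemma \ref{le:dense} shows that it is orthogonal to $h-h_{\delta_x}$. Hence $h=h_{\delta_x}$. Differentiating $h$ and using (\ref{eq:normal}), we get $\langle h_{\delta_t},h_{\delta_x}\rangle=\mathcal I(t,x)$.
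\end{proof}

\subsection{An inequality for analytic functions}

We write $\varphi[t_1,\ldots,t_k]$ for the divided differences of $\varphi$. For a positive measure $\tilde\omega$, let
\[
V_{\tilde\omega}(\varphi)=\frac2\beta\sum_{k\ge1}\frac1k\int\bigl|\varphi[t_1,\ldots,t_k]\bigr|^2d\tilde\omega^{\otimes k}.
\]
The divided difference of $(t-w)^{-1}$ is $(-1)^{k-1}\prod_l(t_l-w)^{-1}$. Comparing with (\ref{eq:cov}), we find
\begin{equation}\label{eq:iso}
V_\omega(\varphi_h)=\|h\|^2,\qquad h\in\HH_0.
\end{equation}
So $|\int\varphi\,d\mu|\le\|h_\mu\|V_\omega(\varphi)^{1/2}$ for $\varphi=\varphi_h$. We need this for functions that are only known to be analytic inside $K$.

\begin{proposition}\label{pro:ineq}
Given $\mu$ and $\epsilon>0$, there are a continuous function $\chi:\R\to[0,1]$ and a compact set $L\subset K$, containing $\supp\chi$ and $\supp\mu$, with the following property. If $U\supset L$ is a finite union of open discs with real centers, and $\varphi$ is analytic on $U$ and real on $U\cap\R$, then
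\begin{equation}\label{eq:ineq}
\left|\int\varphi\,d\mu\right|\le(\|h_\mu\|+\epsilon)\,V_{\chi\omega}(\varphi)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{le:dense} to the difference between $h_\mu$ and the example of an admissible function above. We obtain $h\in\DD$ with $\|h\|\le\|h_\mu\|+\epsilon$ that equals $P_\mu$ outside a compact set $L_0\subset K$.

By the differentiation theorem for measures, $\liminf_{r\to0}\omega([x-r,x+r])/r>0$ for $\omega$-almost every $x$. At such points $\Phi(x)=\infty$, so $\omega(\R\setminus K)=0$. Let $\chi$ increase to the indicator of $K\cap\R$ through continuous functions with compact support in $K\cap\R$ and $\max\chi<1$. The functions $\Phi_\chi$ associated with $\chi\omega$ are lower semicontinuous and increase to $\Phi$. We can therefore fix $\chi$ such that $\Phi_\chi>1$ on $L_0$. Let
\[
L=\{\Phi_\chi\ge1\}\cup\supp\chi\cup\supp\mu.
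\]
This set is compact, and it lies in $K$ because $\Phi\ge\Phi_\chi/\max\chi$.

The measure $\chi\omega$ is again of the form (\ref{eq:K}), with other $c$ and $H$. Its domain $\Omega_\chi$ does not meet $L_0$, so $h=P_\mu$ there. By (\ref{eq:repr}) and (\ref{eq:iso}) for $\chi\omega$, the bound (\ref{eq:ineq}) holds for real linear combinations of the $e_w$ with $w\in\Omega_\chi$.

Such combinations approximate $\varphi$ locally uniformly in $U$. Indeed, real polynomials do so by Runge's theorem, since the complement of $U$ is connected. For large $R$ we have $e_{Re^{i\alpha}}(t)=\sum_{k\ge0}t^kR^{-k-1}\sin(k+1)\alpha$, so each monomial is an integral of these functions over $0<\alpha<\pi$.

It remains to pass to the limit. Let $\Gamma$ be a cycle in $U\setminus L$ that winds once around $L$. Then
\begin{equation}\label{eq:cauchy}
\varphi[t_1,\ldots,t_k]=\frac1{2\pi i}\oint_\Gamma\frac{\varphi(\zeta)\,d\zeta}{\prod_l(\zeta-t_l)}.
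\end{equation}
The norm of this function in $L^2((\chi\omega)^{\otimes k})$ is at most $C\max_\Gamma|\varphi|\,(\max_\Gamma\Phi_\chi)^{k/2}$, and $\max_\Gamma\Phi_\chi<1$. Hence both sides of (\ref{eq:ineq}) are continuous under locally uniform convergence in $U$.
\end{proof}

\section{Fisher information of the eigenvalues}\label{se:fisher}

\subsection{A lower bound for the variance}

In this subsection $N$ is fixed and the $a_j$ are distinct. Let $F$ be a bounded real function of the sample eigenvalues. Let $\varphi$ be the polynomial of degree less than $N$ with $\varphi(a_j)=\p_{a_j}\E_aF$ for all $j$. Put $\omega_j=a_j^2/M$ and
\[
\|\varphi\|_k^2=\sum_{j_1,\ldots,j_k\ \mathrm{distinct}}\varphi[a_{j_1},\ldots,a_{j_k}]^2\,\omega_{j_1}\cdots\omega_{j_k}.
\]

\begin{lemma}\label{le:var}
We have $\displaystyle\frac2\beta\sum_{k=1}^N\frac{e^{-k^2/M}}k\|\varphi\|_k^2\le\Var_aF$.
\end{lemma}

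\begin{proof}
Let $D=\operatorname{diag}(a)$ and $\kappa=\beta M/2$. For a small self-adjoint $A$, real if $\beta=1$, let $\mathcal L_A$ be the likelihood ratio of the whole sample for the covariance $D^{1/2}(I+A)D^{1/2}$ against $D$. It is an analytic function of $A$ with values in $L^2$. Put $u(A)=\E_a(F\mathcal L_A)$. A Gaussian integration gives
\[
\E_a(\mathcal L_A\mathcal L_{A'})=\det(I-AA')^{-\kappa}=\sum_{k\ge0}\frac1{k!}\tr\bigl(W_kA^{\otimes k}A'^{\otimes k}\bigr).
\]
Here $W_k=\sum_{\pi}\kappa^{\mathrm{cyc}(\pi)}\pi$, the sum is over the permutations of the $k$ tensor factors, and $\mathrm{cyc}$ counts cycles. The second equality is the cycle expansion of $\exp(\kappa\sum_l\tr(AA')^l/l)$. Note that
\[
\|W_k\|\le\kappa(\kappa+1)\cdots(\kappa+k-1)\le\kappa^ke^{k^2/M}.
\]
Write the part of $\mathcal L_A$ of degree $k$ as $\mathcal L_k(A^{\otimes k})$, with $\mathcal L_k$ linear on symmetric tensors. The expansion shows that the ranges of the $\mathcal L_k$ are orthogonal and that $\|\mathcal L_k\|^2\le\|W_k\|/k!$. Since $\mathcal L_k^*F=\nabla^ku(0)/k!$, Bessel's inequality yields
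\begin{equation}\label{eq:bessel}
\Var_aF\ge\sum_{k\ge1}\frac{e^{-k^2/M}}{\kappa^k}\frac{\|\nabla^ku(0)\|^2}{k!},\qquad
\frac{\|\nabla^ku(0)\|^2}{k!}=\sum_{|\gamma|=k}\frac{|\p^\gamma u(0)|^2}{\gamma!}.
\end{equation}
The multi-indices refer to any orthonormal basis. For $\beta=2$ we continue $u$ analytically and use the matrix units $E_{ij}$. For $\beta=1$ we use $E_{jj}$ and $(E_{ij}+E_{ji})/\sqrt2$.

We keep only the derivatives along cycles $j_1\to j_2\to\cdots\to j_k\to j_1$ of distinct indices. They can be computed because $u$ depends only on the eigenvalues of the covariance matrix.

Let $\beta=2$ and $A=\sum_l\epsilon_lE_{j_lj_{l+1}}$. In the characteristic polynomial, the factor $\prod_l(x-a_{j_l})$ becomes $\prod_l(x-a_{j_l})-\delta$, where $\delta=\prod_l\epsilon_la_{j_l}$. The root $a_{j_l}$ therefore moves by $\delta/\prod_{p\ne l}(a_{j_l}-a_{j_p})+O(\delta^2)$. It follows that
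\begin{equation}\label{eq:cycle}
\p_{\epsilon_1}\cdots\p_{\epsilon_k}u(0)=a_{j_1}\cdots a_{j_k}\,\varphi[a_{j_1},\ldots,a_{j_k}].
\end{equation}
Each directed cycle comes from $k$ tuples.

Let $\beta=1$ and $k\ge3$. Modulo the squares $\epsilon_l^2$, the same computation applies, with both orientations of the cycle contributing to the determinant. So (\ref{eq:cycle}) is multiplied by $2^{1-k/2}$, and each cycle comes from $2k$ tuples. For $k=2$, the second derivative along one off-diagonal basis element equals the right side of (\ref{eq:cycle}). Here $\gamma!=2$ and each pair comes from two tuples. For $k=1$, (\ref{eq:cycle}) is unchanged.

In every case we obtain $\|\nabla^ku(0)\|^2/k!\ge\frac2{\beta k}\kappa^k\|\varphi\|_k^2$. We insert this in (\ref{eq:bessel}).
\end{proof}

\subsection{Analytic continuation to $K$}

\begin{proposition}\label{pro:cont}
Assume (\ref{eq:A}) with distinct $a_j$. Let $F_N$ be bounded functions with $\Var_aF_N\le1$, and let $\varphi_N$ be the corresponding polynomials. Every compact set $L\subset K$ lies in a finite union $U$ of open discs with real centers such that the following holds along a subsequence. There is an analytic function $\varphi$ on $U$, real on $U\cap\R$, such that for each fixed $k$
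\begin{equation}\label{eq:conv}
\varphi_N[a_{j_1},\ldots,a_{j_k}]-\varphi[a_{j_1},\ldots,a_{j_k}]\to0,
\end{equation}
uniformly over distinct indices with $a_{j_1},\ldots,a_{j_k}\in L$.
\end{proposition}

\begin{proof}
We first choose the discs. For a non-real $\zeta\in K$, let $(p_j)$ be the probability vector proportional to $\omega_j/|\zeta-a_j|^2$. Then $p_j=O(1/N)$, and locally uniformly in $w$,
\[
\tau_N(w):=\sum_j\frac{p_j^2}{\omega_j}|w-a_j|^2\longrightarrow\tau(w):=\frac1{\Phi(\zeta)^2}\int\frac{|w-t|^2}{|\zeta-t|^4}d\omega(t).
\]
The sublevel sets of $\tau$ are discs with a real center, and $\tau(\zeta)=1/\Phi(\zeta)<1$. Thus $\tau<1$ on the segment $[\bar\zeta,\zeta]$. Every point of $K$ lies on such a segment. By compactness, there are $q<1$ and finitely many points $\zeta_i$, with discs $U_i$ covering $L$, such that the corresponding functions satisfy $\tau_{N,i}\le q$ on $U_i$ for large $N$. Let $U=\bigcup U_i$.

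Next we interpolate at random nodes. Let $n=\lceil(\log N)^2\rceil$. For each $i$, draw a list $I_i$ of $n$ independent indices from the probability vector of $\zeta_i$, and condition on all the indices in all the lists being distinct. This event has probability $1-O(n^2/N)$, so the conditioning at most doubles any probability. Denote the resulting average by $\mathbf E$. For an index set $I$, let $\varphi_N^I$ be the Lagrange interpolant of $\varphi_N$ at the nodes $a_j$, $j\in I$. Put $T_i=\mathbf E\varphi_N^{I_i}$.

For $I=\{j_1,j_2,\ldots\}$, Newton's formula reads
\begin{equation}\label{eq:newton}
\varphi_N^I(w)=\sum_{k=1}^{|I|}\varphi_N[a_{j_1},\ldots,a_{j_k}]\prod_{l<k}(w-a_{j_l}).
\end{equation}
By Lemma \ref{le:var}, $\|\varphi_N\|_k^2\le2k$ for $k\le2n$ and large $N$. For $I=I_i$ and $w\in U_i$, the Cauchy--Schwarz inequality bounds the average modulus of the $k$-th term by
\begin{equation}\label{eq:term}
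2\|\varphi_N\|_k\,\tau_{N,i}(w)^{(k-1)/2}\Bigl(\sum_jp_j^2/\omega_j\Bigr)^{1/2}\le C\sqrt k\,q^{k/2}.
\end{equation}
Hence $T_i$ is bounded on $U_i$, uniformly in $N$.

If $w\in U_i\cap U_l$, the last bound in (\ref{eq:term}) also holds for $I=I_i\cup I_l$. Listing $I_i$ first, we get
\[
|\mathbf E\varphi_N^{I_i\cup I_l}(w)-T_i(w)|\le C\sum_{k>n}\sqrt k\,q^{k/2}\to0.
\]
By symmetry, $T_i-T_l\to0$ on $U_i\cap U_l$. By Montel's theorem, along a subsequence the $T_i$ converge locally uniformly to the restrictions of one analytic function $\varphi$ on $U$. It is real on $U\cap\R$.

We now prove (\ref{eq:conv}). Let $I$ be any set of $k$ indices. Listing $I_i$ first in (\ref{eq:newton}), we have on $U_i$
\[
|\varphi_N^{I_i\cup I}(w)-\varphi_N^{I_i}(w)|\le C_k\sum_{\emptyset\ne I'\subset I\setminus I_i}\bigl|\varphi_N[a_j:j\in I_i\cup I']\bigr|\prod_{j\in I_i}|w-a_j|.
\]
Fix $I'\subset I$ and apply the Cauchy--Schwarz inequality in the indices of $I_i$ only. The average of the corresponding term is at most
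\[
2C_k\,q^{n/2}\,\|\varphi_N\|_{n+|I'|}\prod_{j\in I'}\omega_j^{-1/2}\le C_k'\sqrt n\,N^{k/2}q^{n/2},
\]
which tends to $0$ by the choice of $n$. So the polynomials $\mathbf E\varphi_N^{I_i\cup I}$ converge to $\varphi$ locally uniformly in $U_i$, and uniformly in $I$. They agree with $\varphi_N$ at the nodes of $I$. By (\ref{eq:cauchy}), this proves (\ref{eq:conv}) when all the nodes lie in a fixed compact subset of a single $U_i$.

By compactness, this covers all tuples in $L$ of diameter less than some fixed $d>0$, and in particular the case $k=1$. For the other tuples we order the nodes so that $|t_k-t_1|\ge d$, and use induction on $k$ with
\[
\varphi[t_1,\ldots,t_k]=\frac{\varphi[t_2,\ldots,t_k]-\varphi[t_1,\ldots,t_{k-1}]}{t_k-t_1}.\qedhere
\]
\end{proof}

\subsection{The limit of the Fisher information}

For $v\in\R^N$, let $s_v$ be the score of the eigenvalues at $a$ in the direction $v$. It is the conditional expectation of the Gaussian score given the eigenvalues. Hence it is centered and square integrable, and $\E_a(Fs_v)=\sum_jv_j\p_{a_j}\E_aF$ for square integrable functions $F$ of the eigenvalues.

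\begin{proposition}\label{pro:fisher}
Assume (\ref{eq:A}). Suppose that $\sum_j|v_j|$ is bounded, that $v_j=0$ unless $a_j$ lies in a fixed compact set $E\subset K\cap\R$, and that $\sum_jv_j\delta_{a_j}\to\mu$ weakly. Then $\E_as_v^2\to\|h_\mu\|^2$.
\end{proposition}

\begin{proof}
For $h\in\HH_0$, (\ref{eq:Z}) and (\ref{eq:hmu}) give $\E_a(Z(h)s_v)\to\langle h_\mu,h\rangle$ and $\Var_aZ(h)\to\|h\|^2$. Hence $\liminf\E_as_v^2\ge\|h_\mu\|^2$.

For the upper bound, pass to a subsequence that realizes the upper limit. Choose bounded functions $F_N$ with $\Var_aF_N<1$ and
\[
\sum_jv_j\p_{a_j}\E_aF_N>(\E_as_v^2)^{1/2}-1/N.
\]
For fixed $N$, the variance and the left side are continuous in $a$. Keeping the number on the right fixed, and enlarging $E$ and $J$ slightly, we may therefore perturb the $a_j$ by $o(1)$ so that they are distinct.

Fix $\epsilon>0$ and take $\chi$ and $L$ from Proposition \ref{pro:ineq}. Apply Proposition \ref{pro:cont} to $L\cup E$. The case $k=1$ of (\ref{eq:conv}) shows that $\sum_jv_j\varphi_N(a_j)\to\int\varphi\,d\mu$.

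The divided differences of $\varphi$ are continuous on $(\supp\chi)^k$, the measures $\sum_j\omega_j\delta_{a_j}$ converge to $\omega$, and tuples with a repeated index have total weight $O(1/N)$. So (\ref{eq:conv}) also gives, for each $k$,
\[
\int\varphi[t_1,\ldots,t_k]^2\,d(\chi\omega)^{\otimes k}\le\liminf_N\|\varphi_N\|_k^2 .
\]
Lemma \ref{le:var} and Fatou's lemma imply $V_{\chi\omega}(\varphi)\le1$. By (\ref{eq:ineq}), $\int\varphi\,d\mu\le\|h_\mu\|+\epsilon$. Since $\epsilon$ is arbitrary, the proof is complete.
\end{proof}

\section{Asymptotics of the likelihood ratio}\label{se:lr}

\subsection{The contiguous case}

\begin{proof}[Proof of Theorem \ref{thm:lan}]
Let $v=a'-a$ and $a(t)=a+tv$ for $0\le t\le1$. We write $\PP_t$, $\E_t$ and $s_t$ for the law, the expectation and the score at $a(t)$. Let $\mu_t=\sum_jv_j\delta_{a_j(t)}$, so that $\int_0^1\mu_t\,dt=\nu_N$. The density $p_t=d\PP_t/d\PP_0$ is the conditional expectation of a Gaussian likelihood ratio. It is therefore absolutely continuous in $t$, with $\p_tp_t=s_tp_t$. Below, $C$ does not depend on $\epsilon$.

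Fix $\epsilon>0$. The set $\{h_{\delta_x}:x\in E\}$ is compact in $\HH$. We can thus choose orthonormal $h_1,\ldots,h_d\in\HH_0$ such that the projection $\Pi$ onto their span satisfies $\|(1-\Pi)h_{\delta_x}\|\le\epsilon$ for $x\in E$. Put
\[
Z_i=Z(h_i)-\E_0Z(h_i),\qquad b_i(t)=\langle h_{\mu_t},h_i\rangle,\qquad \ell_t=\sum_{i=1}^db_i(t)(Z_i-\E_tZ_i).
\]
We claim that
\begin{equation}\label{eq:score}
\limsup_N\ \sup_t\ \E_t(s_t-\ell_t)^2\le C\epsilon^2.
\end{equation}
Indeed, given any sequence $t_N$, pass to a subsequence on which $\mu_{t_N}$ has a weak limit $\mu$. Expand the square and use Proposition \ref{pro:fisher}, (\ref{eq:Z}) and (\ref{eq:hmu}). The limit is $\|h_\mu\|^2-\|\Pi h_\mu\|^2\le C\epsilon^2$.

By (\ref{eq:Z}), $\p_t\E_tZ_i=b_i(t)+o(1)$ uniformly in $t$, while $\sum_ib_i(t)^2\le\|h_{\mu_t}\|^2\le C$. Let $\Lambda_t=\int_0^t\ell_{t'}\,dt'$. It follows that
\begin{equation}\label{eq:Lambda}
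\Lambda_1=\sum_i\langle h_{\nu_N},h_i\rangle Z_i-\frac12\|\Pi h_{\nu_N}\|^2+o(1),\qquad
\limsup_N\E_0\int_0^1|\ell_t|\,dt\le C.
\end{equation}
In particular, the event $\mathcal A=\{\int_0^1|\ell_t|\,dt\le B\}$ has $\PP_0$-probability at least $1-C/B-o(1)$. Now
\[
p_1e^{-\Lambda_1}-1=\int_0^1(s_t-\ell_t)\,p_t\,e^{-\Lambda_t}dt.
\]
By (\ref{eq:score}), we obtain
\[
\E_0\bigl(1_{\mathcal A}\,|p_1e^{-\Lambda_1}-1|\bigr)\le e^B\sup_t\E_t|s_t-\ell_t|\le Ce^B\epsilon+o(1).
\]
Choosing first $B$ large and then $\epsilon$ small makes $\log p_1-\Lambda_1$ arbitrarily small in probability. We also have $\Pi h_{\nu_N}\to\Pi h_\nu$ and $\|\Pi h_\nu-h_\nu\|\le C\epsilon$, and $\|h_\nu\|=\sigma$ by Lemma \ref{le:kernel}. Together with (\ref{eq:Z}) and (\ref{eq:Lambda}), this shows that for each $\delta>0$,
\begin{equation}\label{eq:final}
\lim_{\substack{h\to h_\nu\\ h\in\HH_0}}\ \limsup_N\ \PP_0\left(\Bigl|\log p_1-Z(h)+\E_0Z(h)+\frac{\sigma^2}2\Bigr|>\delta\right)=0.
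\end{equation}
Since $Z(h)$ is asymptotically Gaussian with variance $\|h\|^2$, (\ref{eq:lan}) follows. Letting $h$ tend to $h_\nu$ slowly enough with $N$, and absorbing the constants, gives the functions $f_N$.
\end{proof}

By Le Cam's first lemma \cite[Lemma 6.4 and Example 6.5]{vdV}, a limit of the form (\ref{eq:lan}) implies mutual contiguity. This proves part 1 of Theorem \ref{thm:dich}.

For Corollary \ref{cor:power}, give the eigenvectors of the covariance matrix the Haar distribution under both hypotheses. The likelihood ratio of the two resulting laws of the sample depends only on the $y_i$, so it equals $p_1$. By the Neyman--Pearson lemma, no test has a larger average power than the test based on $p_1$. The level and power of that test do not depend on the eigenvectors. By Le Cam's third lemma \cite[Example 6.7]{vdV}, $\log p_1$ tends to $\mathcal N(\sigma^2/2,\sigma^2)$ under $\PP_{a'}$, which gives the stated power. By contiguity, $\sum_if_N(y_i)$ has the same limits under both hypotheses.

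\subsection{The singular case}

\begin{proof}[Proof of part 2 of Theorem \ref{thm:dich}]
The measure $\nu$ in (\ref{eq:nu}) does not depend on $N$, and its density is a step function. Since both lists are ordered, segments with opposite directions have disjoint interiors. So $\supp\nu$ is the union of the nontrivial segments, and it contains a point $x$ with $\Phi(x)\le1$. The points $w=x+i\eta$, $\eta>0$, then lie in $\Omega$. By Lemma \ref{le:clt},
\[
\E_{a'}Y_w-\E_aY_w\to\int\frac{d\nu(t)}{t-w},
\]
and the limiting covariances are the same under both laws. By Chebyshev's inequality, it suffices to find combinations of the $Y_w$ for which the limiting ratio of the squared change in mean to the variance is arbitrarily large.

Suppose first that the density jumps at $x$. Then $|\int(t-w)^{-1}d\nu|\ge\log(1/\eta)-C$. For small $\eta$ we have $1-\Phi(w)\ge\Phi(x)-\Phi(w)\ge\eta^2/C$. So the limiting variance $-\frac2\beta\log(1-\Phi(w))$ of $Y_w$ is $O(\log(1/\eta))$, and we let $\eta\to0$.

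Otherwise the density is a nonzero constant $n_0$ near $x$, and $\int e_w\,d\nu\to\pi n_0$ as $\eta\to0$. Average $\im Y_w$ over $w=x+ie^{-s}$, $T\le s\le2T$. The limiting change in mean tends to $\pi n_0$ as $T\to\infty$. Since $G_\Omega\ge0$, the limiting variance is at most
\[
\frac1{\beta T^2}\int_T^{2T}\!\!\int_T^{2T}\log\coth\frac{|s-s'|}2\,ds\,ds'=O(1/T).
\]
As $G-G_\Omega$ is continuous on $\Omega\times\Omega$, the average may be replaced by a Riemann sum.
\end{proof}

In Corollary \ref{cor:two}, Theorem \ref{thm:dich} gives contiguity exactly when $\Phi>1$ between $1$ and $b$. The derivative $z'(w)$ has four zeros, and it equals $1-\Phi(w)$ on the real axis. Outside the segment joining $1$ and $b$ it has exactly one real zero on each side, and these are simple. The other two zeros are therefore non-real exactly when $\Phi>1$ on the segment. This proves the corollary.

\subsection{The optimal statistic}

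\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Formula (\ref{eq:sigma1}) follows by integrating
\[
\mathcal I(t,x)=\frac\beta2\p_t\p_x\log\left|\frac{t-x}{(g(t)-g(x))(1-g(t)g(x))}\right|
\]
over $t$ and $x$ between $\theta$ and $\theta'$.

The boundary $\p K=\{\Phi=1\}$ avoids $\supp\omega$, and $\nabla\Phi\ne0$ on it. At its two real points this holds because $\supp\omega$ lies on one side. So $\p K$ is an analytic Jordan curve, and $g$ continues across it. By Lemma \ref{le:sheet}, $z$ maps its upper arc, from left to right, onto an interval $[\lambda_1,\lambda_2]$. The function $w(z)$ is continuous up to $\R$, and is real outside this interval.

At non-real points of $\p K$ we have $\re z'>1-\Phi=0$. At the two real points we have $z'=0$ and $z''=-\Phi'\neq0$. The function $g+1/g$ takes the same value at the two points of $\p K$ over each $y$. It is therefore an analytic function of $z$ near $[\lambda_1,\lambda_2]$, including the end points. The same is true of $f=-\frac\beta2\log(1+\rho^2-\rho(g+1/g))$.

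Let $f_\epsilon$ be the Poisson integral at height $\epsilon$ of the extended function $f$. Then
\[
\tr f_\epsilon(S)=\frac1\pi\int f'(x)\im Y_{w(x+i\epsilon)}\,dx.
\]
This is the statistic attached, through Riemann sums, to $h^\epsilon=\frac1\pi\int f'(x)R_{w(x+i\epsilon)}dx\in\HH$. The Gaussian Poincar\'e inequality gives $\Var_a\tr\psi(S)\le C\sup|\psi'|^2$ for every $\psi\in C^1$. Since $f_\epsilon'\to f'$ uniformly, $h^\epsilon$ converges to some $h^0\in\HH$, and the variance of $\tr(f-f_\epsilon)(S)$ tends to $0$ uniformly in $N$. In view of (\ref{eq:final}), it remains to show that $h^0=h_\nu$, that is, $h^0=P_\nu$ on $\Omega$.

Fix $w_0\in\Omega$. The $G_\Omega$ term in $h^\epsilon(w_0)$ vanishes as $\epsilon\to0$. Integrating by parts and reflecting the upper arc, we find
\[
h^0(w_0)=\frac1{\pi\beta}\int_{\lambda_1}^{\lambda_2}f'(x)G(w(x+i0),w_0)\,dx=-\frac1{\pi\beta}\re\oint_{\p K}\frac{f(z(\zeta))}{\zeta-w_0}d\zeta,
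\]
with $\p K$ oriented counterclockwise. On $\p K$ we have $f=-\frac\beta2\left(\log(1-\rho g)+\log(1-\rho/g)\right)$. This differs from $-\frac\beta2\log\frac{\zeta-\theta'}{\zeta-\theta}$ by a function analytic in $\overline K$, which does not contribute. Taking the residue at $w_0$, outside the contour, gives
\[
h^0(w_0)=\im\log\frac{w_0-\theta'}{w_0-\theta}=P_\nu(w_0).\qedhere
\]
\end{proof}

\section{Conclusions}

We have found the asymptotic likelihood ratio of the eigenvalues of two Wishart ensembles with a common, arbitrary limiting covariance spectrum. The physical sheet of the spectral curve describes the linear statistics, and the derivative of the mean of any other statistic with bounded variance continues analytically, in the limit, to the complementary set $K$. As a result, a finite rank change of the spectrum escapes consistent detection exactly when it stays inside $K$. In that case linear statistics are optimal among all tests, and the Fisher information is the conformal kernel (\ref{eq:I}).

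The proof uses compactness and gives no rate of convergence. It does not describe spikes that approach $\p K$ as $N$ grows, or the window in which two components of $K$ merge. It also relies on the Gaussian law through Lemma \ref{le:var}, and the corresponding question for other entry distributions is not treated here.

\end{document}
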